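\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Semisimple Fr\'echet algebras have a unique topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a semisimple Fr\'echet algebra, commutative or not, carries only one Fr\'echet algebra topology and has only continuous derivations. In the separable case we determine when it has a unique Polish ring topology, and when its affine groups have a unique Polish group topology.
\end{abstract}

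\maketitle

\section{Introduction}

An \emph{F-algebra} is an associative algebra over $\R$ or $\C$ with a vector space topology that comes from a complete translation-invariant metric and makes multiplication continuous. It is a \emph{Fr\'echet algebra} if the topology is defined by a sequence of submultiplicative seminorms. Our algebras need not be unital, commutative or separable. A Fr\'echet algebra has a \emph{unique topology} if no other topology makes it a Fr\'echet algebra.

Uniqueness fails when there is too little multiplication. Give an infinite-dimensional Banach space the zero product. Every discontinuous linear bijection of the space is then an algebra automorphism, and it carries the topology to a different one. This algebra is equal to its Jacobson radical. An algebra is \emph{semisimple} if its Jacobson radical is zero.

In 1967 Johnson proved that any two complete algebra norms on a semisimple algebra are equivalent \cite{Johnson}. In 1971 Carpenter proved that a \emph{commutative} semisimple Fr\'echet algebra has a unique topology \cite{Carpenter1}. Whether the norm and commutativity can both be dropped is a long-standing question, which to our knowledge has remained open; see \cite{Dales,Frag} for background. Our first theorem answers it.

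\begin{theorem}\label{thm:main}
Every semisimple Fr\'echet algebra has a unique topology. In fact, no other topology makes it an F-algebra.
\end{theorem}

Johnson's proof uses that maximal modular left ideals are closed. Aupetit's later proof \cite{Aupetit} uses that the norm bounds the spectral radius. Both facts survive in a Fr\'echet algebra whose group of invertible elements is open, and uniqueness is known for such algebras \cite{Frag}. Both already fail for the algebra of entire functions. Carpenter's proof works with characters, and a noncommutative algebra may have none.

We deduce Theorem~\ref{thm:main} from a general continuity criterion, Theorem~\ref{thm:criterion}, which also applies to derivations and surjective homomorphisms. Call a finite-dimensional simple ideal of a semisimple algebra a \emph{block}. Each block is a direct factor, isomorphic to $M_k(\R)$, $M_k(\C)$ or $M_k(\Hq)$ for some $k$.

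\begin{theorem}\label{thm:maps}
Let $A$ be a semisimple Fr\'echet algebra.
\begin{enumerate}
\item[(i)] Every derivation $A\to A$ is continuous.
\item[(ii)] A surjective homomorphism from an F-algebra to $A$ is continuous if its projection to each block of $A$ is continuous. In particular, it is always continuous if $A$ has no blocks.
\end{enumerate}
\end{theorem}

Part (i) is due to Johnson and Sinclair for Banach algebras \cite{JS} and to Carpenter for commutative Fr\'echet algebras \cite{Carpenter2}. Removing the condition on blocks from (ii) would, for $A=\C$, settle Michael's problem on the continuity of characters \cite{Michael}. We make no claim about that problem.

We also consider topologies that ignore the scalars. A \emph{Polish} ring or group topology is one that is separable and completely metrizable. The field $\C$ has many Polish ring topologies because it has discontinuous automorphisms. This turns out to be the only source of non-uniqueness.

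\begin{theorem}\label{thm:polish}
Let $A$ be a separable semisimple Fr\'echet algebra. The following are equivalent.
\begin{enumerate}
\item[(i)] No block of $A$ is isomorphic to $M_k(\C)$ for any $k$.
\item[(ii)] $A$ has a unique Polish ring topology.
\end{enumerate}
If $A$ is unital and $n\ge2$, they are also equivalent to the following.
\begin{enumerate}
\item[(iii)] The group $A^n\rtimes\GL_n(A)$ has a unique Polish group topology.
\end{enumerate}
\end{theorem}

The closest precedents are Kaplansky's theorem on ring isomorphisms between semisimple Banach algebras \cite{Kaplansky} and, for (iii), the case $A=\R$, due to Al-Tameemi and Kallman \cite{AK}.

Our proof of Theorem~\ref{thm:polish} uses an idea from the proof by Ghaswala, Iyer, Lyman and Vlamis that mapping class groups have a unique Polish group topology \cite{GILV}. They replace a geometric condition, fixing a curve, by an equation involving a distinguished element, a Dehn twist. The solution set of an equation is closed in every Hausdorff group topology, and a general continuity theorem does the rest. Here the distinguished elements are idempotents, and the sets they cut out are the blocks.

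Idempotents also appear in the proof of Theorem~\ref{thm:main}, where the difficulty is that $A$ may have no nontrivial ones. Most of our work goes into showing that a second topology would create some. For this we use an algebraic condition that forces a geometric one: left multiples of $b^2-\lambda b$ annihilate approximate eigenvectors of $b$ with eigenvalue $\lambda$. We combine it with the classical gliding hump argument \cite{Johnson,JS}.

Pulling back the topology along an automorphism or an involution gives an F-algebra topology. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{corollary}
All automorphisms and all involutions of a semisimple Fr\'echet algebra are continuous. \qed
\end{corollary}

Section~\ref{sec:sets} collects general lemmas on algebraically defined sets. Theorems~\ref{thm:main} and~\ref{thm:maps} are proved in Section~\ref{sec:frechet}, and Theorem~\ref{thm:polish} in Section~\ref{sec:polish}.

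\section{Algebraic sets}\label{sec:sets}

To compare two topologies, we will show that they agree on certain algebraically defined subsets and conclude that the identity map has closed graph. The following standard facts then finish the argument.

\begin{lemma}[{\cite[9.10 and 14.12]{Kechris}, \cite[2.12 and 2.15]{Rudin}}]\label{lem:graph}
A homomorphism between Polish groups is continuous if it is Borel or has closed graph. A linear map between complete metrizable topological vector spaces is continuous if it has closed graph. In both settings, such a continuous map is a homeomorphism if it is bijective. \qed
\end{lemma}

Following \cite{GILV}, call a subset of a group or ring \emph{algebraically closed} if it is closed in every Hausdorff group or ring topology. Centralizers are examples, since they are defined by equations $xg=gx$. So is $zA=\{x:zx=x\}$ when $z$ is an idempotent in a ring $A$.

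Write $A^+$ for the algebra obtained by adjoining an identity $1$ to $A$. Recall that
\[
\rad A=\rad A^+=\{s\in A: 1-xs\text{ is invertible in }A^+\text{ for all }x\in A^+\}.
\]

\begin{lemma}\label{lem:blocks}
In a semisimple algebra $A$, every nonzero finite-dimensional ideal contains a block. Every block is a matrix algebra over $\R$, $\C$ or $\Hq$, and equals $zA$ for a central idempotent $z$. In particular, blocks are algebraically closed.
\end{lemma}

\begin{proof}
A finite-dimensional ideal $I$ has $\rad I=I\cap\rad A=0$. By the theorems of Wedderburn and Frobenius, it is a product of matrix algebras of the stated kind. Let $J$ be one factor and $z$ its identity. Then $AJ=(AJ)J\subseteq IJ\subseteq J$, and similarly $JA\subseteq J$, so $J$ is a block. For $a\in A$, both $az$ and $za$ lie in $J$, so $az=zaz=za$. Hence $z$ is central and $J=zA$.
\end{proof}

A finite-dimensional vector space has only one Hausdorff vector space topology. For ring topologies we need the following well-known substitute.

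\begin{lemma}\label{lem:real}
The rings $M_k(\R)$ and $M_k(\Hq)$ have a unique Polish ring topology.
\end{lemma}

\begin{proof}
Let $\sigma$ be a Polish ring topology on such a ring $J$. The center $\R$ of $J$ is an intersection of centralizers, so $(\R,\sigma)$ is a Polish ring. The set $[0,\infty)$ is $\sigma$-analytic because it is the set of squares. Its complement, the set of negatives of nonzero squares, is also $\sigma$-analytic. By Suslin's theorem \cite[14.11]{Kechris}, $[0,\infty)$ is $\sigma$-Borel, and so are its translates. Thus the identity $(\R,\sigma)\to\R$ is Borel, and it is a homeomorphism by Lemma~\ref{lem:graph}.

A real basis of $J$ now gives a continuous additive bijection $\R^d\to(J,\sigma)$. This is also a homeomorphism by Lemma~\ref{lem:graph}.
\end{proof}

We treat homomorphisms and derivations together, using a standard notion from automatic continuity theory (see \cite{Dales}). Let $X$ be an abelian group with a complete invariant metric, and let $A$ be a Fr\'echet algebra. An additive map $T\colon X\to A$ is \emph{intertwining} if for every $a\in A$ there are continuous endomorphisms $L_a,R_a$ of $X$ such that
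\[
x\mapsto T(L_ax)-a\,T(x)\qquad\text{and}\qquad x\mapsto T(R_ax)-T(x)\,a
\]
are continuous. Surjective homomorphisms from F-algebras are intertwining: let $L_a$ and $R_a$ be multiplication by a preimage of $a$. Derivations of $A$ are intertwining too, with $L_a$ and $R_a$ multiplication by $a$. The \emph{separating ideal} of $T$ is
\[
S=\{b\in A:\ Tx_k\to b\text{ for some sequence }x_k\to0\}.
\]

\begin{lemma}\label{lem:separating}
The set $S$ is a closed additive subgroup of $A$ that contains $AS$ and $SA$. If $S=0$, then $T$ has closed graph.
\end{lemma}

\begin{proof}
The closure of the graph is a subgroup of $X\times A$, and $(x,b)$ lies in it exactly when $b-Tx\in S$. Hence $S$ is a closed subgroup, and the graph is closed if $S=0$. If $x_k\to0$ and $Tx_k\to b$, then $R_ax_k\to0$ and $T(R_ax_k)\to ba$. So $SA\subseteq S$, and $AS\subseteq S$ by symmetry.
\end{proof}

\section{Fr\'echet algebras}\label{sec:frechet}

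In this section we show that a nonzero separating ideal in a semisimple Fr\'echet algebra contains a block. We first prove that its elements have finite spectrum at each Banach algebra level, and then use this to construct idempotents.

Until Theorem~\ref{thm:criterion}, $A$ is a complex Fr\'echet algebra and $T\colon X\to A$ is an intertwining map with separating ideal $S$. Fix submultiplicative seminorms $p_1\le p_2\le\cdots$ defining the topology, and extend them to $A^+$ by $p_m(a+\lambda)=p_m(a)+|\lambda|$. Let $B_m$ be the Banach algebra completion of $A^+/\ker p_m$, and let $\pi_m\colon A^+\to B_m$ be the natural map. Write $\Sp(a)$ for the spectrum of $a$ in $A^+$, and $\Sp_m(a)$ for the spectrum of $\pi_m(a)$ in $B_m$.

\begin{lemma}[{\cite[\S5]{Michael}}]\label{lem:AM}
The algebra $A^+$ is the inverse limit of the $B_m$, and $\Sp(a)$ is the increasing union of the sets $\Sp_m(a)$. \qed
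\end{lemma}

We need something for our algebraic conditions to act on, as mapping classes act on curves. Berberian's construction \cite{Berberian} supplies it. Let $E_m=\ell^\infty(B_m)/c_0(B_m)$, normed by the upper limit. The algebra $A^+$ acts on $E_m$ by left multiplication through $\pi_m$, and $\|a\xi\|\le p_m(a)\|\xi\|$.

\begin{lemma}\label{lem:eigen}
If $\lambda$ is a boundary point of $\Sp_m(b)$, then $b\xi=\lambda\xi$ for some unit vector $\xi\in E_m$.
\end{lemma}

\begin{proof}
Choose $\mu_k\notin\Sp_m(b)$ tending to $\lambda$, and put $r_k=(\mu_k-\pi_m(b))^{-1}$. Then $\|r_k\|\ge|\mu_k-\lambda|^{-1}\to\infty$. The unit vectors $u_k=r_k/\|r_k\|$ satisfy
\[
(\pi_m(b)-\lambda)u_k=(\mu_k-\lambda)u_k-\|r_k\|^{-1}1\longrightarrow0 .
\]
Let $\xi$ be the class of $(u_k)$.
\end{proof}

The next proof sums a series in $X$ and evaluates $T$ on the sum, although $T$ may be discontinuous. This is possible because the tail of the series satisfies an algebraic divisibility condition. The form of the series is the one used for the stability lemma of Jewell and Sinclair \cite{JewellSinclair}; see \cite{Thomas} for Fr\'echet spaces.

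\begin{proposition}\label{prop:finite}
If $b\in S$, then $\Sp_m(b)$ is finite for every $m$.
\end{proposition}

\begin{proof}
Suppose that $\Sp_m(b)$ is infinite. An infinite compact subset of $\C$ has infinite boundary. So Lemma~\ref{lem:eigen} gives distinct nonzero scalars $\lambda_1,\lambda_2,\dots$ and unit vectors $\xi_n\in E_m$ with $b\xi_n=\lambda_n\xi_n$. Define additive maps
\[
\Lambda_n\colon X\to E_m,\qquad \Lambda_n(x)=T(x)\xi_n .
\]
Each $\Lambda_n$ is discontinuous: if $x_k\to0$ and $Tx_k\to b$, then $\Lambda_n(x_k)\to\lambda_n\xi_n\ne0$.

Put $a_j=b^2-\lambda_jb\in A$ and $R_j=R_{a_j}$. Put $P_j=R_1\cdots R_j$, with $P_0$ the identity. We have $a_j\xi_n=c_{jn}\xi_n$, where $c_{jn}=\lambda_n(\lambda_n-\lambda_j)$ vanishes exactly when $j=n$. Since $T$ is intertwining, $\Lambda_nR_j-c_{jn}\Lambda_n$ is continuous. By induction on $j$, so is $\Lambda_nP_j-c_{1n}\cdots c_{jn}\Lambda_n$. Therefore
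\[
\Lambda_nP_j\text{ is continuous for }j\ge n,\qquad \Lambda_nP_{n-1}\text{ is discontinuous.}
\]
A discontinuous additive map into a normed space is unbounded on every neighborhood of $0$. Indeed, a bound $C$ on a neighborhood $U$ gives the bound $C/N$ on the neighborhood $\{x:Nx\in U\}$.

Let $d$ be the metric on $X$. Choose $x_1,x_2,\ldots\in X$ successively so that
\begin{enumerate}
\item[(a)] $d(R_{n+1}\cdots R_{j-1}x_j,0)\le2^{-j}$ for $0\le n<j$, an empty product being the identity;
\item[(b)] $\|\Lambda_nP_{j-1}x_j\|\le2^{-j}$ for $1\le n<j$;
\item[(c)] $\|\Lambda_jP_{j-1}x_j\|\ge j+1+\bigl\|\sum_{i<j}\Lambda_jP_{i-1}x_i\bigr\|$.
\end{enumerate}
This can be done because (a) and (b) hold for all $x_j$ in some neighborhood of $0$, and (c) can be achieved in any neighborhood of $0$.

By (a), the series $y_n=\sum_{j>n}R_{n+1}\cdots R_{j-1}x_j$ converges for every $n\ge0$. Continuity of $P_n$ gives
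\[
y_0=\sum_{j\le n}P_{j-1}x_j+P_ny_n .
\]
For $n\ge1$, the map $\Lambda_nP_n$ is continuous, so (b) gives
\[
\|\Lambda_nP_ny_n\|=\Bigl\|\sum_{j>n}\Lambda_nP_{j-1}x_j\Bigr\|\le1 .
\]
Together with (c), this shows that $\|\Lambda_n(y_0)\|\ge n$ for all $n$. But $\|\Lambda_n(y_0)\|\le p_m(Ty_0)$ for all $n$, a contradiction.
\end{proof}

The passage from finite spectra to finite dimension goes back to Kaplansky \cite{Kaplansky} for Banach algebras. Here the spectrum in $A^+$ can still be infinite, so we argue one level at a time. Two idempotents $e,f$ are \emph{orthogonal} if $ef=fe=0$, and we write $f\le e$ if $f=efe$. If $e\in S$, then $eAe\subseteq S$.

\begin{lemma}\label{lem:orthogonal}
For fixed $m$, there is no infinite sequence of pairwise orthogonal idempotents $e_n\in S$ with $\pi_m(e_n)\ne0$ for all $n$.
\end{lemma}

\begin{proof}
Given such a sequence, choose distinct $\lambda_n>0$ with $\lambda_np_n(e_n)\le2^{-n}$. The series $b=\sum\lambda_ne_n$ converges in $A$. Its terms $e_n(\lambda_ne_n)$ lie in $S$, so $b\in S$. Since $(b-\lambda_n)e_n=0$ and $\pi_m(e_n)\neq0$, every $\lambda_n$ lies in $\Sp_m(b)$. This contradicts Proposition~\ref{prop:finite}.
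\end{proof}

\begin{lemma}\label{lem:riesz}
If $c\in S$ and $\Sp(c)\ne\{0\}$, then there is $q\in A$ such that $cq=qc$ is a nonzero idempotent.
\end{lemma}

\begin{proof}
Fix a nonzero $\lambda\in\Sp(c)$. Each $\Sp_m(c)$ is finite, so the holomorphic functional calculus defines $q_m=g(\pi_m(c))$, where $g(t)=1/t$ near $\lambda$ and $g(t)=0$ near every other point of $\Sp_m(c)$. The functional calculus commutes with the maps $B_{m+1}\to B_m$. By Lemma~\ref{lem:AM}, the $q_m$ therefore define an element $q\in A^+$.

This element satisfies $cq=qc$ and $qcq=q$, since these identities hold in every $B_m$. Hence $q\in A$ and $cq$ is idempotent. Finally, $\pi_m(cq)\ne0$ for any $m$ with $\lambda\in\Sp_m(c)$.
\end{proof}

\begin{lemma}\label{lem:primitive}
If $S\not\subseteq\rad A$, then $S$ contains a nonzero idempotent $e$ such that
\begin{enumerate}
\item[(i)] the only idempotents in $eAe$ are $0$ and $e$, and
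\item[(ii)] every $c\in eAe$ is either invertible in $eAe$ or has $\Sp(c)=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $s\in S\setminus\rad A$ and $x\in A^+$ with $1\in\Sp(xs)$. The element $(xs)^2=(xsx)s$ lies in $S$ and has $1$ in its spectrum. By Lemma~\ref{lem:riesz}, $S$ contains a nonzero idempotent $e_0$.

Call an idempotent $f$ \emph{$m$-primitive} if $\pi_m(f)\ne0$ and every idempotent $f'\le f$ has $\pi_m(f')\in\{0,\pi_m(f)\}$. We claim that if $f\in S$ is an idempotent with $\pi_k(f)\ne0$, and $m\ge k$, then there is an $m$-primitive $f'\le f$ with $\pi_k(f')\ne0$.

Suppose not. Then $f$ is a sum of two orthogonal idempotents, both nonzero under $\pi_m$. At least one is nonzero under $\pi_k$. Keep that one and set the other aside. The one we kept is not $m$-primitive either, so we can repeat the process indefinitely. The idempotents set aside are pairwise orthogonal, lie in $S$, and are nonzero under $\pi_m$. This contradicts Lemma~\ref{lem:orthogonal} and proves the claim.

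Fix $k\ge1$ with $\pi_k(e_0)\ne0$, and choose a $k$-primitive $e_k\le e_0$. Given an $m$-primitive $e_m$, use the claim to choose an $(m+1)$-primitive $e_{m+1}\le e_m$ with $\pi_m(e_{m+1})\ne0$. Then $\pi_m(e_{m+1})=\pi_m(e_m)$. So the $e_m$ converge to an idempotent $e\in S$, with $e\le e_m$ and $\pi_m(e)=\pi_m(e_m)\ne0$ for all $m\ge k$.

Let $f\le e$ be a nonzero idempotent. For all large $m$ we have $\pi_m(f)\ne0$ and $f\le e_m$, so $\pi_m(f)=\pi_m(e)$. Thus $f=e$, which proves (i).

If $c\in eAe$ and $\Sp(c)\ne\{0\}$, take $q$ as in Lemma~\ref{lem:riesz}. The nonzero idempotent $cq=qc$ lies in $eAe$, so it equals $e$. Then $eqe$ is an inverse of $c$ in $eAe$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop:ideal}
If $A$ is semisimple and $S\ne0$, then $S$ contains a nonzero finite-dimensional ideal of $A$.
\end{proposition}

\begin{proof}
Take $e$ from Lemma~\ref{lem:primitive}, and fix $m$ with $\pi_m(e)\ne0$. We first show that $eAe=\C e$.

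Let $c\in eAe$ be non-invertible in $eAe$. Then $c$ has no left inverse there. Indeed, if $uc=e$, then $cu$ is a nonzero idempotent, and so $cu=e$. It follows that for every $x\in A^+$, the element $exc=(exe)c$ is non-invertible in $eAe$, and hence has spectrum $\{0\}$. The elements $e(xc)$ and $(xc)e=xc$ have the same nonzero spectrum, so $1-xc$ is invertible. Thus $c\in\rad A=0$.

So $eAe$ is a division algebra. The seminorm $p_m$ is nonzero on it and is therefore a norm. The Gelfand--Mazur theorem gives $eAe=\C e$.

Now put $V=Ae$ and $W=eA$. Multiplication is a bilinear pairing $W\times V\to\C e$, and this pairing is nondegenerate. Indeed, if $v\in V$ and $Wv=0$, then $(xv)^2=xv(ex)v=0$ for every $x\in A^+$, so $v\in\rad A=0$. The argument for $W$ is symmetric.

Suppose that $V$ is infinite-dimensional. Then we can choose $v_n\in V$ and $w_n\in W$ with $w_iv_j=\delta_{ij}e$. To pass from $n$ to $n+1$, take $v_{n+1}\ne0$ annihilated by $w_1,\dots,w_n$, take $w\in W$ with $wv_{n+1}=e$, and set
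\[
w_{n+1}=w-\sum_{i\le n}(wv_i)w_i .
\]
The elements $f_n=v_nw_n=v_new_n$ are pairwise orthogonal idempotents in $S$. Since $w_nf_nv_n=e$, we have $\pi_m(f_n)\ne0$ for all $n$. This contradicts Lemma~\ref{lem:orthogonal}.

Hence $V$ is finite-dimensional, and by nondegeneracy so is $W$. The finite sums of products $vw$, with $v\in V$ and $w\in W$, form a finite-dimensional ideal of $A$. This ideal contains $e$ and lies in $S$.
\end{proof}

We now return to algebras over either field.

\begin{theorem}\label{thm:criterion}
Let $A$ be a real or complex semisimple Fr\'echet algebra, and let $T\colon X\to A$ be intertwining. Suppose that $x\mapsto zT(x)$ is continuous whenever $z$ is the identity of a block. Then $T$ has closed graph.
\end{theorem}

\begin{proof}
We first check that Proposition~\ref{prop:ideal} also holds for real $A$. The complexification $A_\C=A\oplus iA$ is a complex Fr\'echet algebra, with seminorms
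\[
p_m'(w)=\inf\Bigl\{\sum|\lambda_j|\,p_m(a_j):\ w=\sum\lambda_ja_j,\ \lambda_j\in\C,\ a_j\in A\Bigr\}.
\]
It is semisimple, because the radical commutes with separable algebraic extension of scalars \cite[Theorem 5.17]{Lam}.

The map $(x,y)\mapsto Tx+iTy$ from $X\oplus X$ to $A_\C$ is intertwining. For right multiplication by $a+ia'$, use the endomorphism
\[
(x,y)\mapsto(R_ax-R_{a'}y,\ R_{a'}x+R_ay),
\]
and proceed likewise on the left. The separating ideal of this map is $S\oplus iS$. If $S\ne0$, then $S\oplus iS$ contains a nonzero finite-dimensional ideal of $A_\C$. The real parts of its elements form a nonzero finite-dimensional ideal of $A$ inside $S$.

Over either field, then, if $S\ne0$, Lemma~\ref{lem:blocks} shows that $S$ contains the identity $z$ of some block. Choose $x_k\to0$ with $Tx_k\to z$. Then $zTx_k\to z\ne0$, contrary to the hypothesis. So $S=0$, and Lemma~\ref{lem:separating} applies.
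\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma$ be an F-algebra topology on $A$. The identity map $T\colon(A,\sigma)\to A$ is intertwining. For each block $zA$, the map $x\mapsto zx$ is continuous from $(A,\sigma)$ to $(zA,\sigma)$. The two topologies agree on $zA$, since it is finite-dimensional. So $T$ has closed graph by Theorem~\ref{thm:criterion}, and it is a homeomorphism by Lemma~\ref{lem:graph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Let $D$ be a derivation and $zA$ a block. Being linear, $D$ is continuous on the finite-dimensional space $zA$. Hence $x\mapsto zD(x)=D(zx)-D(z)x$ is continuous. Part (i) now follows from Theorem~\ref{thm:criterion} and Lemma~\ref{lem:graph}. Part (ii) is immediate from the same two results.
\end{proof}

Without semisimplicity, the argument still confines the difference between two topologies to the radical.

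\begin{proposition}
Let $A$ be a complex algebra with two Fr\'echet algebra topologies. If a sequence tends to $0$ in one and to $b$ in the other, then $b\in\rad A$.
\end{proposition}

\begin{proof}
Suppose not, and apply Lemma~\ref{lem:primitive} to the identity map. We obtain an idempotent $e$ as in that lemma, and a sequence $x_k$ tending to $0$ in the first topology and to $e$ in the second.

Let $c\in eAe$. If $c-\lambda e$ is non-invertible in $eAe$, then $\Sp(c-\lambda e)=\{0\}$, and so $c-\mu e$ is invertible in $eAe$ for every $\mu\ne\lambda$. Thus the spectrum of $c$ in $eAe$ has at most one point. Let $p$ be any submultiplicative seminorm with $p(e)\ne0$. Passing to the completion of $eAe/\ker p$ shows that there is such a point $\chi(c)$, and that $|\chi(c)|\le p(c)$.

The first topology now gives $\chi(ex_ke)\to0$. The second gives $\chi(ex_ke)-1=\chi(ex_ke-e)\to0$, a contradiction.
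\end{proof}

\begin{remark}
In Theorem~\ref{thm:main} the second topology may be any F-algebra topology, but the first may not. The measurable functions $[0,1]\to\C$, modulo null sets and with convergence in measure, form a semisimple F-algebra. Kusraev showed that it has a nontrivial automorphism fixing every idempotent \cite{Kusraev}. Such an automorphism is discontinuous, since simple functions are dense. We do not know whether Theorem~\ref{thm:main} extends to all semisimple locally convex F-algebras.
\end{remark}

\section{Polish rings}\label{sec:polish}

Let $A$ be a separable semisimple Fr\'echet algebra. The criterion of Theorem~\ref{thm:criterion} asks only that $T$ be additive, so it applies to topologies for which scalar multiplication is not known to be continuous.

\begin{proof}[Proof that (i) and (ii) of Theorem~\ref{thm:polish} are equivalent]
Assume (i), and let $\sigma$ be a Polish ring topology on $A$. An abelian Polish group admits a complete invariant metric \cite{Klee}, so the identity $T\colon(A,\sigma)\to A$ is an intertwining map. Each block $zA$ is algebraically closed, and is therefore a Polish ring under $\sigma$. By (i) and Lemma~\ref{lem:real}, the two topologies agree on $zA$. Hence $x\mapsto zT(x)$ is continuous. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:graph}, $T$ is a homeomorphism.

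Conversely, suppose that a block $zA$ is isomorphic to $M_k(\C)$. As a topological ring, $A$ is the product of $zA$ and $\{x:zx=0\}$. Apply a discontinuous field automorphism of $\C$ to the matrix entries in the first factor, and the identity to the second factor. This gives a discontinuous ring automorphism $\alpha$ of $A$. Pulling back the topology along $\alpha$ gives a second Polish ring topology.
\end{proof}

\subsection{Affine groups}

Suppose now that $A$ is unital and $n\ge2$. Let $G=A^n\rtimes\GL_n(A)$, with product $(v,g)(w,h)=(v+gw,gh)$. The map $(v,g)\mapsto(v,g,g^{-1})$ identifies $G$ with a closed subset of $A^n\times M_n(A)^2$, and this makes $G$ a Polish group. As in \cite{GILV}, we recover its topology from centralizers.

\begin{proof}[Proof that (ii) and (iii) of Theorem~\ref{thm:polish} are equivalent]
If (ii) fails, then so does (i), and the automorphism $\alpha$ above induces a discontinuous automorphism of $G$. So (iii) fails.

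Assume (ii), and let $\sigma$ be a Polish group topology on $G$. Identify $A^n$ with the subgroup $V$ of translations, and let $\epsilon_1,\dots,\epsilon_n$ be its standard basis. Conjugation by $(v,g)$ acts on $V$ by $w\mapsto gw$. The following subgroups are algebraically closed, and hence Polish under $\sigma$.
\begin{itemize}
\item The subgroup $V$, which is the common centralizer of $\epsilon_1,\dots,\epsilon_n$.
\item The subgroup $\GL_n(A)$, which is the centralizer of $(0,-1)$.
\item Each $V_i=\epsilon_iA$. This is the centralizer in $V$ of the diagonal matrix with $1$ in position $i$ and $-1$ in the other diagonal positions.
\item The subgroup $U=\{1+xE_{12}:x\in A\}$. It consists of those $g\in\GL_n(A)$ with $g\epsilon_j=\epsilon_j$ for $j\ne2$ and $g\epsilon_2-\epsilon_2\in V_1$.
\end{itemize}

Transport $\sigma$ from $V_1$ to a Polish additive group topology $\sigma_A$ on $A$. Conjugating by permutation matrices shows that each $V_i$ gives the same topology. The map $U\to V_1$ defined by $g\mapsto g\epsilon_2-\epsilon_2$ is a commutator map, so it is $\sigma$-continuous. It is also a group isomorphism, so by Lemma~\ref{lem:graph} the subgroup $U$ gives the topology $\sigma_A$ as well. The identity
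\[
(1+xE_{12})(\epsilon_2y)-\epsilon_2y=\epsilon_1xy
\]
now shows that multiplication is $\sigma_A$-continuous. By (ii), $\sigma_A$ is the given topology of $A$.

Addition $V_1\times\dots\times V_n\to V$ is a continuous isomorphism of Polish groups, so $\sigma$ restricts to the usual topology on $V$. For $h=(v,g)\in G$, we have
\[
h\,(0,-1)\,h^{-1}\,(0,-1)=2v,\qquad h\epsilon_ih^{-1}=g\epsilon_i,\qquad h^{-1}\epsilon_ih=g^{-1}\epsilon_i .
\]
Hence $v$, $g$ and $g^{-1}$ are $\sigma$-continuous functions of $h$. So the identity $(G,\sigma)\to G$ is continuous, and it is a homeomorphism by Lemma~\ref{lem:graph}.
\end{proof}

\end{document}
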